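# $Z$-vortices and Bridgeland stability conditions on projective surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Hitchin–Kobayashi correspondence for Bridgeland stability conditions on an arbitrary smooth complex projective surface $X$. To a central charge $Z$ and a phase in $(0,\pi)$ we attach an elliptic system on two-term complexes of holomorphic vector bundles over $X$, whose solutions we call $Z$-vortices. Once the volume exceeds a constant depending only on $X$, an object of that phase is Bridgeland polystable if and only if it is represented by a $Z$-vortex, and the vortex is unique. The stability condition is fixed rather than sent to a limit, and there is no hypothesis on the rank, the singularities or the symmetry of the object.

## 1. Introduction

By the theorem of Donaldson and Uhlenbeck–Yau [Do, UY], slope polystability of a holomorphic vector bundle is detected by an elliptic equation for a Hermitian metric. Dervan, McCarthy and Sektnan [DMS] asked for an equation playing the same role for Bridgeland stability. They proposed the $Z$-critical equation, and solved it in the large volume limit on sufficiently smooth, asymptotically $Z$-stable bundles. In their theorem the bundle is fixed first and the volume is then made large. It therefore sees neither the walls at finite volume nor the objects which are not vector bundles.

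Much less is known for a fixed stability condition. Keller–Scarpa [KS] derive stability inequalities from positive solutions in rank two on surfaces. Collins–Zhang [CZ] obtain a non-perturbative correspondence for a class of equivariant bundles, with a notion of stability conjecturally equivalent to Bridgeland's; see also [LS]. There are also known obstacles. Already for line bundles on the blow-up of $\mathbb P^2$, solvability is strictly stronger than Bridgeland stability [CS]. In rank at least three, the positivity condition giving ellipticity can degenerate among pointwise solutions [BP]. The general problem of attaching canonical metrics to polystable objects is central to the programme of Haiden–Katzarkov–Kontsevich–Pandit [HKKP].

In this paper we answer the question for surfaces, using a different equation. Let $X$ be a smooth complex projective surface, and let $\omega,B\in \mathrm{NS}(X)_{\mathbb R}$ with $\omega$ ample. Let $\sigma_{\omega,B}$ be the standard stability condition, with heart $\mathcal A_{\omega,B}$ and central charge
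$$Z(E)=-\int_Xe^{-i\omega}e^{-B}\operatorname{ch}(E).$$
Fix a phase $\varphi\in(0,\pi)$ and set
$$\ell(F)=\frac{\operatorname{Im}(e^{-i\varphi}Z(F))}{\sin\varphi}.$$

The term $\operatorname{ch}_2(F)$, which makes the $Z$-critical equation nonlinear in the curvature, occurs in $\ell(F)$ with coefficient one. The same is true of $\chi(F,G)/g$ for any vector bundle $G$ of rank $g$. Thus a *background bundle* $G$ determines $\eta\in\mathrm{NS}(X)_{\mathbb R}$ and $\tau\in\mathbb R$ by
$$\ell(F)=\frac{\chi(F,G)}{g}+\delta(F),\qquad \delta(F)=\eta\cdot c_1(F)-\tau\operatorname{rk}F. \tag{1.1}$$
We represent the first term by the dimension of a vector space, and only the second by curvature.

Let $v$ be a Chern character with $\arg Z(v)=\varphi$. A complex of *type $v$* is a holomorphic map
$$\psi:V\otimes G\longrightarrow M,$$
where $V$ is a vector space of dimension $-\chi(v,G)$, $M$ is a vector bundle, and $\operatorname{ch}(\operatorname{Cone}\psi)=v$. It *represents* the object $\operatorname{Cone}\psi\in D^b(X)$.

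Put $\lambda=-\delta(G)-1/g$, and suppose that $\eta$ is ample and $\lambda>0$. Choose a Kähler form $\tilde\eta\in\eta$, a Hermitian metric on $G$ and a constant $\kappa>\lambda\dim V$. Write $\mathrm{vol}=\tilde\eta^2/\int_X\tilde\eta^2$. A *$Z$-vortex* is a complex of type $v$ with smooth Hermitian metrics $h_M$ on $M$ and $h_V$ on $V\otimes\mathcal O_X$ such that
$$
\begin{aligned}
\tfrac{i}{2\pi}F_{h_M}\wedge\tilde\eta+(\psi\psi^*-\tau\operatorname{Id}_M)\,\mathrm{vol}&=0,\\
\kappa\,\tfrac{i}{2\pi}F_{h_V}\wedge\tilde\eta-(\operatorname{tr}_G\psi^*\psi-\lambda\operatorname{Id}_V)\,\mathrm{vol}&=0.
\end{aligned}\tag{1.2}
$$

**Theorem 1.1.** *There are constants $R,C>0$ and vector bundles $T_1,T_2,\dots$ with $\operatorname{ch}(T_n)=n\operatorname{ch}(T_1)$, all depending only on $X$, with the following property. Whenever $\omega^2\ge R\sin^2\varphi$, there is a line bundle $L$ such that the backgrounds $G=L\otimes K_X\otimes T_n$ have $\eta$ ample and $\lambda>0$, and the following holds for every $v$ with $\arg Z(v)=\varphi$ and every $n>C\delta(v)^2$.*

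*An object of $D^b(X)$ with Chern character $v$ is a $\sigma_{\omega,B}$-polystable object of $\mathcal A_{\omega,B}$ if and only if it is represented by a $Z$-vortex. The $Z$-vortex is unique up to isometric isomorphism.*

Note that $\eta$, $\tau$ and $\delta$ do not depend on $n$. The theorem identifies the isomorphism classes of solutions of (1.2) with the points of the Bridgeland moduli space.

The essential point is that $R$ does not depend on the object. For one stability condition with $\omega^2\ge R$, the theorem covers every Chern character of phase in $(0,\pi)$, however many walls separate the stability condition from the large volume limit. The remaining phase $\pi$ is classical: its stable objects are skyscraper sheaves and shifts of slope stable bundles, and the latter are governed by the Hermite–Einstein equation. Some lower bound on the volume is needed for equations of this form (Remark 2.7).

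At large volume we obtain a criterion for Gieseker stability without the smoothness hypothesis on the graded object made in [Le, DMS].

**Corollary 1.2.** *Let $\omega$ be an integral ample class and let $v$ have positive rank. Put $B=K_X/2-b\omega$, where $b\in\mathbb Z$ is large enough that $\omega\cdot\operatorname{ch}^B_1(v)>0$. For $k\gg0$, a torsion-free sheaf with Chern character $v$ is Gieseker polystable if and only if it is represented by a $Z$-vortex for $\sigma_{k\omega,B}$, with background as in Theorem 1.1.*

The sheaf need not be locally free, although the solution is smooth. For vector bundles, a non-local criterion in terms of balanced metrics is due to Wang [Wa].

The equations (1.2) are twisted coupled vortex equations, for which the analysis was carried out in [GP, BGK, AG]. They are solvable exactly when the *system* $(V,M,\psi)$ satisfies a slope condition, recalled in Section 2.2. That condition involves only ranks and degrees of subsheaves. Bridgeland stability involves $\operatorname{ch}_2$, and subobjects whose rank may exceed that of the object. The new content of this paper is that the two conditions agree.

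**Theorem 1.3.** *In the setting of Theorem 1.1, taking cones is a bijection from isomorphism classes of semistable systems of type $v$ to isomorphism classes of $\sigma_{\omega,B}$-semistable objects of $\mathcal A_{\omega,B}$ with Chern character $v$. It preserves stability and polystability in both directions. Here $M$ is only assumed to be torsion-free, and is automatically locally free.*

Both directions follow from a sharp Brill–Noether inequality, $\operatorname{ext}^1(Q,G)\le g\,\delta(Q)$, for objects $Q$ of bounded size whose phases are at least $\varphi$. The difficulty is the group $\operatorname{Ext}^2(Q,G)$, which stability does not force to vanish. We first remove from $Q$ subobjects for which the inequality holds with room to spare. The sections of what remains grow quickly under multiplication by polynomials, and a dimension count then kills $\operatorname{Ext}^2$ for a general $G$.

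Several ideas come from earlier work.

- The use of an inequality for sections to compare two notions of stability follows the constructions of Gieseker moduli spaces by Simpson and Le Potier [HL, §4.4] and by Álvarez-Cónsul–King [AK].
- The use of a general bundle of large rank to kill cohomology goes back to Faltings [Fa].
- Slope stability of kernel bundles was related to wall-crossing by Feyzbakhsh [Fe].
- On $\mathbb P^2$ and some del Pezzo surfaces, Bridgeland stability has been identified with quiver stability [ABCH, AM2]. On K3 and abelian surfaces it has been identified with stability of Fourier–Mukai transforms [MYY]. These arguments use derived equivalences which a general surface lacks.
- Oz–Pantev–Waldram [OPW] proposed vortex equations as a description of brane–antibrane systems.

### 1.1. Outlook

Theorem 1.1 does not address the solvability of the $Z$-critical equation itself, and it is limited to surfaces. Stability conditions are now known to exist on all projective varieties [LLL+]. It is natural to ask whether in dimension $d$ they are detected by vortex equations on complexes with $d$ terms. It would also be interesting to know whether the dependence on the choice of $T_n$ disappears as $n\to\infty$.

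## 2. Preliminaries

We write $K=K_X$, $\operatorname{ch}^B=e^{-B}\operatorname{ch}$, and $\mathcal H^i$ for cohomology sheaves. The symbols $\hom$ and $\operatorname{ext}^i$ denote dimensions.

### 2.1. Stability conditions

Measure slopes by $\omega\cdot\operatorname{ch}^B_1/\operatorname{rk}$. The heart $\mathcal A_{\omega,B}$ consists of the complexes $E$ with cohomology in degrees $-1$ and $0$ such that:

- $\mathcal H^{-1}(E)$ is torsion-free, with all Harder–Narasimhan slopes $\le0$;
- the torsion-free quotient of $\mathcal H^0(E)$ has all Harder–Narasimhan slopes $>0$.

**Theorem 2.1** ([Br, AB], [MS, Theorem 6.10]). *The pair $\sigma_{\omega,B}=(\mathcal A_{\omega,B},Z)$ is a Bridgeland stability condition, depending continuously on $(\omega,B)$.*

Inserting $\sqrt{\operatorname{Td}(X)}$ into $Z$ shifts $B$ by $K/4$, shifts $\omega^2$ by a constant and rescales $\operatorname{Im}Z$. Our results therefore cover this central charge as well.

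Let $\mathcal S$ be the abelian category consisting of zero and the $\sigma_{\omega,B}$-semistable objects of $\mathcal A_{\omega,B}$ with $\arg Z=\varphi$. Its simple objects are the stable ones. Expanding the definition of $\ell$ gives
$$\ell=\operatorname{ch}_2^D-\frac{\rho^2}{2}\operatorname{rk},\qquad D=B-\omega\cot\varphi,\qquad \rho^2=\frac{\omega^2}{\sin^2\varphi}. \tag{2.1}$$

The next lemma says that $\mathcal S$ depends only on $\ell$. It is a form of the nested wall theorem [Ma]; compare [Li]. As usual, $\mathcal P(I)$ denotes the objects whose Harder–Narasimhan phases, in units of $\pi$, lie in $I$.

**Lemma 2.2.** *Let $u$ be ample with $u^2=1$, and let $|x|<\rho$. The heart $\mathcal A_{u,D+xu}$ with central charge $-\ell+i\,u\cdot\operatorname{ch}_1^{D+xu}$ is a stability condition, for which $\mathcal P(1/2)=\mathcal S$.*

*Proof.* The central charge of $\sigma_{\sqrt{\rho^2-x^2}\,u,\,D+xu}$ has real part $-\ell+x\,u\cdot\operatorname{ch}_1^{D+xu}$. Our pair is obtained from it by a shear and a rescaling of the imaginary part. We thus have a connected continuous family of stability conditions with the same real part. The member with $u=\omega/\sqrt{\omega^2}$ and $x=\sqrt{\omega^2}\cot\varphi$ has $\mathcal P(1/2)=\mathcal S$.

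It remains to show that $\mathcal P(1/2)$ is locally constant. Let $\mathcal P,\mathcal P'$ be slicings in the family at distance less than $1/8$, and let $E\in\mathcal P(1/2)$. The $\mathcal P'$-factors of $E$ lie in $\mathcal P((1/4,3/4))$. The first factor $A$ is therefore a subobject of $E$ in $\mathcal P((0,1])$, so $\ell(A)\le0$. Hence all the $\mathcal P'$-phases of $E$ lie in $(3/8,1/2]$. Since $\ell(E)=0$, they equal $1/2$. The reverse inclusion is symmetric. ∎

We will also use the Bogomolov inequality together with the Hodge index theorem. If a torsion-free sheaf $P$ is slope semistable for a real ample class $\eta$, then
$$\operatorname{ch}_2^D(P)\le\frac{(\eta\cdot\operatorname{ch}_1^D(P))^2}{2\eta^2\operatorname{rk}P}. \tag{2.2}$$

### 2.2. $Z$-vortices

Fix a background $G$ with $\eta$ ample. A *system* is a map $\psi:V\otimes G\to M$, with $V$ a finite-dimensional vector space and $M$ a torsion-free sheaf, possibly zero. A *subsystem* is a pair $V'\subset V$, $M'\subset M$ with $\psi(V'\otimes G)\subset M'$. Put
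$$\theta(V,M)=\delta(M)+\lambda\dim V=\delta(\operatorname{Cone}\psi)-\frac{\dim V}{g}. \tag{2.3}$$
When $M$ is a bundle, this is the sum of the integrated traces of the left-hand sides of (1.2). If $\dim V=-\chi(\operatorname{Cone}\psi,G)$, then $\theta=\ell(\operatorname{Cone}\psi)$ by (1.1). In particular $\theta=0$ for systems of type $v$.

**Definition 2.3.** A system is *semistable* if $\theta(V,M)=0$ and $\theta(V',M')\le0$ for all subsystems. It is *stable* if in addition it is non-zero and the inequality is strict whenever $0<\dim V'+\operatorname{rk}M'<\dim V+\operatorname{rk}M$. It is *polystable* if it is a direct sum of stable systems.

Our analytic input is the following case of the theorem of Álvarez-Cónsul and García-Prada, for the quiver with one arrow twisted by $G$.

**Theorem 2.4** ([AG, Theorem 3.1]). *Let $\kappa>0$, and let $(V,M,\psi)$ be a system with $M$ locally free and $\theta(V,M)=0$. Define $\kappa$-stability and $\kappa$-polystability as in Definition 2.3, but testing all saturated subsheaves $\mathcal V'\subset V\otimes\mathcal O_X$ and $M'\subset M$ with $\psi(\mathcal V'\otimes G)\subset M'$, and using*
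$$\theta_\kappa(\mathcal V',M')=\delta(M')+\kappa\,\eta\cdot c_1(\mathcal V')+\lambda\operatorname{rk}\mathcal V'.$$
*Then (1.2) has a solution if and only if the system is $\kappa$-polystable. The solution is unique up to automorphisms of the system.*

**Corollary 2.5.** *Suppose in addition that $\lambda>0$, that $\kappa>\lambda\dim V$, and that $\eta$ has degree at least one on every curve. Then (1.2) has a solution if and only if the system is polystable.*

*Proof.* Saturating $M'$ does not decrease $\theta$, so $\kappa$-stability implies stability.

Conversely, suppose the system is stable, and take a saturated pair $(\mathcal V',M')$. The sheaf $(V\otimes\mathcal O_X)/\mathcal V'$ is torsion-free and globally generated. Either it is trivial, or its first Chern class is non-zero and effective. In the first case $\mathcal V'=V'\otimes\mathcal O_X$ and $\theta_\kappa=\theta$. In the second case $\eta\cdot c_1(\mathcal V')\le-1$. Since $\delta(M')=\theta(0,M')\le0$, we then have $\theta_\kappa\le-\kappa+\lambda\dim V<0$.

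Thus the two notions of stability agree. So do the two notions of polystability, as direct summands of $V\otimes\mathcal O_X$ are constant. ∎

**Remark 2.6.** Like the $Z$-critical equation, (1.2) is a moment map equation [AG]. Since it is linear in the curvature, it is elliptic without any subsolution hypothesis.

**Remark 2.7.** A solution with $V\ne0$ has $\lambda\dim V=\int|\psi|^2\,\mathrm{vol}\ge0$, which forces $\delta(G)<0$. Riemann–Roch gives
$$\frac{\delta(G)}{g}=\frac{(\eta+K/2)^2}{2}+\left(\frac{c_1(G)^2}{2g^2}-\frac{\operatorname{ch}_2(G)}{g}\right)-\chi(\mathcal O_X)-\frac{\rho^2}{2}.$$
On a fake projective plane, $K$ is ample, $K^2=9$ and $\chi(\mathcal O_X)=1$. For any $G$ satisfying the Bogomolov inequality, a solution with $V\neq0$ therefore requires $\rho^2>1/4$. But for $B=\omega$ the object $\mathcal O_X[1]$ is always stable [AM1], and has $\rho^2=\omega^2$. So with such backgrounds the volume bound cannot be dropped.

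## 3. A Brill–Noether inequality

We will repeatedly use the following fact. If a coherent sheaf $W$ on a smooth connected curve is generically generated by sections, then
$$h^0(W)\le\operatorname{rk}W+\deg W. \tag{3.1}$$
Indeed, $W$ contains $\mathcal O^{\oplus\operatorname{rk}W}$ with quotient of length $\deg W$.

### 3.1. The background bundles

Fix a very ample divisor $H$ with $H\pm K$ ample, and write $\mathcal O(1)=\mathcal O_X(H)$. Choose sections $x_0,x_1,x_2$ of $\mathcal O(1)$ without common zero, such that $\Gamma_0=\{x_2=0\}$ is smooth. They define a finite map $X\to\mathbb P^2$.

Set $C_0=8(1+14H^2)$, and fix an integer $t$ with
$$t+2>2C_0,\qquad c_t:=\chi(\mathcal O_X)-\frac{K^2}{8}-\frac{(t+1)H^2}{2}\le-1-43H^2. \tag{3.2}$$
Let $S\subset H^0(\mathcal O(t))$ be the space of forms of degree $t$ in the $x_i$. Then $\dim S=(t+1)(t+2)/2>C_0(t+1)$.

An element $\gamma\in\operatorname{Hom}(\mathbb C^n,\mathbb C^{(t+1)n}\otimes S)$ defines a map $\mathcal O(-t)^{n}\to\mathcal O^{(t+1)n}$. Let $T_n$ be its cokernel, and put $g=tn$.

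**Lemma 3.1.** *There is an integer $m\ge t+4$ such that, for every $n$ and general $\gamma$, the following hold.*

1. *$T_n$ is locally free of rank $g$, and $T_n|_{\Gamma_0}\cong\mathcal O_{\Gamma_0}(1)^{g}$.*
2. *The bundle $G=K\otimes T_n$ has $G^\vee(m)$ globally generated and $H^1(G(-m))=0$.*
3. *Let $\mathbb C^{(t+1)n}\to U$ and $U\otimes S\to U'$ be surjections of vector spaces with $\dim U'>(t+1)\dim U$ and $(\dim U\cdot\dim S)^2<n$. Then the image of $\gamma$ in $\operatorname{Hom}(\mathbb C^n,U')$ is non-zero.*

*Proof.* For $n=1$, take the monomials $x_0^ix_1^{t-i}$ with $0\le i\le t$, and add $x_2^t$ to the one with $i=1$. These forms have no common zero, so the cokernel $T_*$ is a bundle. On the line $x_2=0$ in $\mathbb P^2$ they form a basis of the binary forms of degree $t$, so the cokernel there is $\mathcal O(1)^t$.

Choose $m\ge t+4$ such that $T_*^\vee$ and $T_*^\vee\otimes K^{-1}$ are $m$-regular. Fibrewise injectivity, this splitting type on the line, and $m$-regularity are open conditions on $\gamma$, and they hold for $T_*^{\oplus n}$. This proves (1), and (2) follows by Serre duality.

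For (3), fix $u=\dim U$ and $u'=\dim U'$; there are finitely many possibilities. The pairs consisting of a surjection to $\mathbb C^u$ and a $u'$-dimensional quotient of $\mathbb C^u\otimes S$ form a variety of dimension at most
$$(t+1)nu+(u\dim S)^2<n\big((t+1)u+1\big)\le nu'.$$
Each pair imposes $nu'$ independent linear conditions on $\gamma$. A general $\gamma$ therefore satisfies these conditions for no pair. ∎

We fix such a $T_n$ for each $n$. These choices are independent of the stability condition.

### 3.2. Normalising the stability condition

Tensoring by $L^{-1}$ replaces $B$ and $D$ by $B-c_1(L)$ and $D-c_1(L)$, and replaces the background $L\otimes K\otimes T_n$ by $K\otimes T_n$. It does not change $\eta$, $\lambda$ or the statement of Theorem 1.3. We may therefore take $G=K\otimes T_n$, and translate $D$ by a line bundle of our choice.

By Serre duality and Riemann–Roch,
$$\frac{\chi(F,G)}{g}=\frac{(t+1)\chi(F)-\chi(F(t))}{t}=\chi(F)-H\cdot c_1(F)-\frac{tH^2-K\cdot H}{2}\operatorname{rk}F.$$
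Comparison with (2.1) gives
$$\eta=\frac K2+H-D,\qquad \tau=\frac{\rho^2-D^2}{2}+\chi(\mathcal O_X)-\frac{tH^2-K\cdot H}{2}. \tag{3.3}$$
Put $y=\eta\cdot H$ and $s=\tau/y$.

**Lemma 3.2.** *There is a constant $R$, depending only on the choices in Section 3.1, such that if $\rho^2\ge R$ then after a translation of $D$*
$$y\ge6m^2H^2,\qquad 4<s<6,\qquad \eta-\Big(1-\frac1m\Big)\frac{y}{H^2}H\ \text{ is ample}.$$

*Proof.* Put $r=\rho/\sqrt{H^2}$. Translate $D$ into a bounded fundamental domain for $\mathrm{NS}(X)$, and then by a multiple of $H$. In this way we arrange that $-D=kH+e$, where $e\cdot H=0$, $e$ lies in a fixed bounded set, and $k\in\mathbb R$ satisfies $r-k\in[9/2,11/2]$. As $r\to\infty$, (3.3) gives
$$\eta=kH+O(1),\qquad y=kH^2+O(1),\qquad \tau=\tfrac12(r^2-k^2)H^2+O(1).$$
Hence $s=r-k+O(1/r)$, and all three conditions hold for large $r$. ∎

We assume this normalisation from now on, and write $T=T_n$. For sheaves on $X$, degrees and slopes now mean
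$$\deg F=\eta\cdot c_1(F)/y,\qquad \mu(F)=\deg F/\operatorname{rk}F.$$
Thus $\mu(\mathcal O(k))=k$ and $|\mu(K)|<1$. An effective class $\xi$ satisfies
$$\deg\xi\ge\Big(1-\frac1m\Big)\frac{H\cdot\xi}{H^2}\ge\frac{H\cdot\xi}{2H^2}. \tag{3.4}$$
In particular $\eta$ has degree at least one on every curve.

For $b\in\mathbb R$, let $\mathcal T_b$ consist of the sheaves whose torsion-free quotient has all slopes $>b$. Let $\mathcal F_b$ consist of the torsion-free sheaves with all slopes $\le b$. The tilted heart $\mathcal A_b=\langle\mathcal F_b[1],\mathcal T_b\rangle$ carries the non-negative additive function $d_b=\deg-\,b\operatorname{rk}$.

We use two of these hearts. The first is $\mathcal A_s$, and we note that $\delta=y\,d_s$. The second is $\mathcal A_\beta$, where
$$\beta=-t-1.$$
It contains $\mathcal O(-t)$, $\mathcal O$ and the globally generated bundle $T$.

**Lemma 3.3.**

1. *Every non-zero subsheaf of $G$ has slope at most $3$. In particular $G[1]\in\mathcal A_s$ and $\lambda>0$.*
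2. *A slope semistable sheaf $P$ with $\beta\le\mu(P)<s+1/y$ has $\ell(P)<0$.*
3. *The heart $\mathcal A_s$ with central charge $-\ell+i\delta$ is a stability condition with $\mathcal P(1/2)=\mathcal S$.*

*Proof.* (1) Let $F\subset G$ be saturated of rank $r$. Restricting to $\Gamma_0$ gives $H\cdot c_1(F)\le r(K\cdot H+H^2)\le2rH^2$. As $G^\vee(m)$ is globally generated, $F$ embeds in $\mathcal O(m)^r$, so $rmH-c_1(F)$ is effective. By (3.4),
$$m-\mu(F)\ge(1-1/m)(m-2)\ge m-3.$$
It follows also that $\lambda\ge yg(s-3)-1/g>0$.

(2) By (2.2), $\ell(P)\le p(\mu(P))\operatorname{rk}P$, where
$$p(b)=\frac{(yb-\eta\cdot D)^2}{2\eta^2}-\frac{\rho^2}{2}=y(b-s)+\frac{y^2}{2\eta^2}\Big(b-1-\frac{\mu(K)}{2}\Big)^2+c_t .$$
The second expression follows from (3.3). Intersecting the ample class of Lemma 3.2 with $\eta$ gives $y^2/(2\eta^2)\le H^2$. Therefore
$$p(s+1/y)\le1+43H^2+c_t\le0,\qquad p(\beta)\le-y(t+5)+(t+3)^2H^2<0.$$
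By convexity, $p<0$ on $[\beta,s+1/y)$.

(3) Take $u=\eta/\sqrt{\eta^2}$, and choose $x$ with $\eta\cdot(D+xu)=\tau$. The inequality $p(s)<0$ says that $|x|<\rho$. Now apply Lemma 2.2 and rescale the imaginary part. ∎

From now on $\mathcal P$ denotes the slicing of this stability condition. Thus $\mathcal P([1/2,1])$ consists of the objects of $\mathcal A_s$ all of whose quotients have $\ell\ge0$.

### 3.3. Objects with many sections

**Definition 3.4.** An object $F\in\mathcal A_\beta$ is *strongly generated* if it is a quotient in $\mathcal A_\beta$ of a trivial bundle and $\mathcal H^0(F)\in\mathcal T_7$. An object of $\mathcal A_\beta$ is *sparse* if it has no non-zero strongly generated subobject in $\mathcal A_\beta$.

**Lemma 3.5.** *Suppose that $F$ is strongly generated, or that $F=A[1]$ with $A\in\mathcal T_\beta\cap\mathcal F_s$. Then $F\in\mathcal A_s$ and*
$$\operatorname{ext}^1(F,G)\le\tfrac56\,g\,\delta(F).$$
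*If $F$ is strongly generated and non-zero, then $\ell(F)\ge1$.*

*Proof.* In both cases it is clear that $F\in\mathcal A_s$. Moreover $F$ is the cone of a map $N\to\mathcal O^u$ with $N\in\mathcal T_\beta$. In the first case $N$ is the kernel in $\mathcal A_\beta$, which is a sheaf by the long exact cohomology sequence. In the second case $N=A$ and $u=0$.

The slopes of $G(-m)$ are at most $3-m\le\beta$, so $\operatorname{Hom}(N,G(-m))=0$. Together with $H^1(G(-m))=0$, this gives
$$\operatorname{Ext}^1(F,G(-m))=0. \tag{3.5}$$

Put $A=\mathcal H^{-1}(F)$ and $P=\mathcal H^0(F)$. The sheaf $P$ is globally generated and lies in $\mathcal T_7$. Let $A_0$ and $\bar A$ be the kernel and image of the evaluation map $A\to\operatorname{Hom}(A,G)^*\otimes G$, and let $\bar F$ be the cone of $A_0[1]\to F$. For $j\ge0$, every map $A\to G(-j)$ kills $A_0$. Hence $\operatorname{Ext}^1(\bar F,G(-j))=\operatorname{Ext}^1(F,G(-j))$.

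Take a general curve $\Gamma\in|H|$. By (3.5) and the restriction sequences for $\Gamma$,
$$\operatorname{ext}^1(F,G)\le\sum_{j=0}^{m-1}\Big(\hom_\Gamma\big(\bar A|_\Gamma,G(-j)|_\Gamma\big)+\operatorname{ext}^1_\Gamma\big(P|_\Gamma,G(-j)|_\Gamma\big)\Big). \tag{3.6}$$

Consider the first term, and put $r=\operatorname{rk}\bar A$. Since $\bar A$ embeds in a sum of copies of $G$, its slopes are at most $3$. Since also $A_0\in\mathcal F_s$, we have
$$r\le sr-\deg\bar A\le d_s(F).$$
Furthermore $\bar A$ embeds in $\mathcal O(m)^r$. So $(\bar A|_\Gamma)^\vee(m)$ is generically generated, and by (3.4) its degree on $\Gamma$ is at most $2H^2(mr-\deg\bar A)\le2mH^2d_s(F)$. The bundle $G(-j)|_\Gamma$ embeds in $\mathcal O_\Gamma(m)^g$. By (3.1), the first term is at most $g(1+2mH^2)d_s(F)$.

By Serre duality on $\Gamma$, the second term equals $\hom_\Gamma(T|_\Gamma,P(j+1)|_\Gamma)$. As $T$ is generated by $(t+1)n\le2g$ sections, (3.1) bounds it by
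$$2g\big(\operatorname{rk}P+H\cdot c_1(P)+mH^2\operatorname{rk}P\big).$$
Since $P\in\mathcal T_7$ and $s<6$, we have $\operatorname{rk}P\le d_s(P)$ and $\deg P\le7d_s(P)$. Also $d_s(P)\le d_s(F)$. By (3.4), the second term is at most $2g(1+14H^2+mH^2)d_s(F)$.

As $m\ge31$, each summand of (3.6) is at most $5mH^2g\,d_s(F)$. Hence $\operatorname{ext}^1(F,G)\le5m^2H^2g\,d_s(F)\le\frac56g\,\delta(F)$.

Finally, let $F\neq0$ be strongly generated. The groups $\operatorname{Ext}^i(F,G)=\operatorname{Ext}^{2-i}(T,F)^*$ vanish for $i<0$ for degree reasons. They vanish for $i>2$ because $T,F\in\mathcal A_\beta$. So $\chi(F,G)\ge-\operatorname{ext}^1(F,G)$, and (1.1) gives $\ell(F)\ge\delta(F)/6$.

If $F$ is not a zero-dimensional sheaf, then $d_s(F)\ge1/(2H^2)$, so $\ell(F)\ge1$. If it is zero-dimensional, then $\ell(F)$ is its length. ∎

### 3.4. Objects with few sections

For $Q\in\mathcal A_\beta$ and a subspace $U\subset\operatorname{Hom}(\mathcal O,Q)$, let $US$ be the image of $U\otimes S$ in $\operatorname{Hom}(\mathcal O(-t),Q)$.

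**Lemma 3.6.** *If $Q$ is sparse, then every such $U$ satisfies*
$$\dim U\le C_0\,d_\beta(Q),\qquad \dim US\ge\frac{\dim S}{C_0}\dim U.$$

*Proof.* Let $F_U\subset Q$ be the image of $U\otimes\mathcal O\to Q$ in $\mathcal A_\beta$. We prove both inequalities by induction on $\dim U$, the first with $F_U$ in place of $Q$.

Let $U\ne0$. Then $F_U$ is not strongly generated, so the maximal quotient $P$ of $\mathcal H^0(F_U)$ lying in $\mathcal F_7$ is non-zero. It is generated by $U$, and $F_U\to P$ is an epimorphism in $\mathcal A_\beta$.

Put $r=\operatorname{rk}P$. We have $H^0(P(-8))=0$, and $H\cdot c_1(P)\le14H^2r$ by (3.4). Restricting to a general $\Gamma\in|H|$ and using (3.1) gives
$$h^0(P)\le\sum_{j=0}^7h^0(P(-j)|_\Gamma)\le8(r+14H^2r)=C_0r.$$
So the kernel $U_1$ of $U\to H^0(P)$ is a proper subspace of codimension at most $C_0r$.

The object $F_{U_1}$ lies in the kernel of $F_U\to P$. Hence
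$$d_\beta(F_{U_1})\le d_\beta(F_U)-d_\beta(P)\le d_\beta(F_U)-r.$$
This gives the inductive step for the first inequality.

Since $\mathcal O(-t)\in\mathcal A_\beta$, we may regard $US$ as a subspace of $\operatorname{Hom}(\mathcal O(-t),F_U)$. The map $US\to H^0(P(t))$ kills $U_1S$. Its image has dimension at least $r\dim S$, because $U$ contains $r$ sections which are independent at the generic point of $P$. So $\dim US\ge\dim U_1S+r\dim S$, which gives the inductive step for the second inequality. ∎

Set $C=(C_0(t+8)\dim S)^2$. For the rest of the paper, fix $\Delta\ge0$ and $n>C\Delta^2$.

**Lemma 3.7.** *Let $Q\in\mathcal A_\beta\cap\mathcal P([1/2,1])$ be sparse, with $\delta(Q)\le\Delta$. Then $\operatorname{Ext}^i(Q,G)=0$ for $i\ne1$, and*
$$\operatorname{ext}^1(Q,G)=g\big(\delta(Q)-\ell(Q)\big).$$

*Proof.* The vanishing for $i\le0$ holds because $Q,G[1]\in\mathcal A_s$. The vanishing for $i\ge3$ follows from Serre duality, because $T,Q\in\mathcal A_\beta$. By (1.1), it remains to show that $\operatorname{Hom}(T,Q)=0$.

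If $\mathcal H^0(Q)$ has positive rank, its last slope Harder–Narasimhan factor is a quotient of $Q$ in $\mathcal A_s$. That factor has $\ell\ge0$, so its slope is at least $s+1/y$ by Lemma 3.3(2). Therefore $\operatorname{rk}Q\le\operatorname{rk}\mathcal H^0(Q)\le\delta(Q)$, and
$$d_\beta(Q)=d_s(Q)+(s-\beta)\operatorname{rk}Q\le(t+8)\Delta.$$

Suppose there is a non-zero map $T\to Q$. Its composition with $\mathcal O^{(t+1)n}\to T$ is non-zero, since $\operatorname{Hom}(\mathcal O(-t)[1],Q)=0$. We obtain a surjection from $\mathbb C^{(t+1)n}$ to a non-zero subspace $U\subset\operatorname{Hom}(\mathcal O,Q)$, and the image of $\gamma$ in $\operatorname{Hom}(\mathbb C^n,US)$ vanishes.

By Lemma 3.6, $\dim US>(t+1)\dim U$ and $(\dim U\cdot\dim S)^2\le C\Delta^2<n$. This contradicts Lemma 3.1(3). ∎

### 3.5. The inequality

**Proposition 3.8.** *Let $Q\in\mathcal P([1/2,1])$ with $\delta(Q)\le\Delta$. Then*
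$$\operatorname{ext}^1(Q,G)\le g\,\delta(Q).$$
*Equality holds if $Q\in\mathcal S$. Conversely, if equality holds and $\operatorname{Hom}(\mathcal P(1),Q)=0$, then $Q\in\mathcal S$.*

*Proof.* Let $A$ be the maximal subsheaf of $\mathcal H^{-1}(Q)$ lying in $\mathcal T_\beta$. Then $A[1]$ is a subobject of $Q$ in $\mathcal A_s$, and the quotient $Q_0$ lies in $\mathcal A_s\cap\mathcal A_\beta$.

If $Q_0$ is not sparse, choose a non-zero strongly generated $F\subset Q_0$, and let $Q_1$ be the quotient in $\mathcal A_\beta$. The sheaf $\mathcal H^0(Q_1)$ is a quotient of $\mathcal H^0(Q_0)$, so $Q_1\in\mathcal A_s$. The sequence $0\to F\to Q_0\to Q_1\to0$ is therefore exact in both hearts.

Repeat this step. By Lemma 3.5 each step lowers $\ell$ by at least one, while $\ell\ge0$ on all quotients of $Q$ in $\mathcal A_s$. So the process stops.

We obtain an exact sequence $0\to Q'\to Q\to\bar Q\to0$ in $\mathcal A_s$. The object $Q'$ is an iterated extension of objects covered by Lemma 3.5, and $\bar Q$ satisfies the hypotheses of Lemma 3.7. Hence
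$$\frac{\operatorname{ext}^1(Q,G)}{g}\le\tfrac56\delta(Q')+\delta(\bar Q)-\ell(\bar Q)=\delta(Q)-\tfrac16\delta(Q')-\ell(\bar Q).$$
This proves the inequality.

Equality forces $Q'\in\mathcal P(1)$ and $\ell(\bar Q)=0$. If also $\operatorname{Hom}(\mathcal P(1),Q)=0$, then $Q'=0$ and $\ell(Q)=0$, so $Q\in\mathcal S$.

Finally let $Q\in\mathcal S$, so that all its subobjects in $\mathcal A_s$ have $\ell\le0$. If $A\neq0$, then Lemma 3.3(2), applied to its Harder–Narasimhan factors, gives $\ell(A[1])>0$. So $A=0$. Similarly $Q$ is sparse, by Lemma 3.5. Lemma 3.7 now gives equality. ∎

## 4. Bridgeland stability of complexes admitting $Z$-vortices

In this section we prove that the cone of a semistable system is Bridgeland semistable.

**Lemma 4.1.** *Let $E$ be the cone of a system. Then $E\in\mathcal P((-\infty,1])$ and $\operatorname{Hom}(\mathcal P(1),E)=0$. If $\mathcal H^0(E)$ has no torsion-free quotient of slope less than $s$, then $E\in\mathcal P([0,1])$.*

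*Proof.* The sheaf $\mathcal H^{-1}(E)\subset V\otimes G$ has slopes at most $3<s$. Every sheaf is an extension of an object of $\mathcal A_s[-1]$ by an object of $\mathcal A_s$. This gives the first claim. The last claim follows because slope semistable sheaves of slope $s$ lie in $\mathcal P(0)$.

An object of $\mathcal P(1)$ is an extension of a zero-dimensional sheaf by $N[1]$, where $N$ is zero or slope semistable of slope $s$. We have $\operatorname{Hom}(N[1],E)=\operatorname{Hom}(N,\mathcal H^{-1}(E))=0$. For a point $x$ we have $\operatorname{Hom}(\mathcal O_x,E)=0$, since $\operatorname{Hom}(\mathcal O_x,M)=0$ and $\operatorname{Ext}^1(\mathcal O_x,G)=0$. ∎

The next lemma turns subobjects of the cone into subsystems.

**Lemma 4.2.** *Let $E$ be the cone of a system $(V,M,\psi)$, and let $F\to E\to Q$ be an exact triangle with $F\in\mathcal A_s$ and $Q\in\mathcal P([0,1])$. Let $V'\subset V$ be the smallest subspace such that $F\to E\to V\otimes G[1]$ factors through $V'\otimes G[1]$. Then $\dim V'\le\operatorname{ext}^1(F,G)$, and there is a subsystem $(V',M')$ with*
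$$\theta(V',M')\ge\delta(F)-\frac{\dim V'}{g}.$$

*Proof.* The composition is an element of $V\otimes\operatorname{Ext}^1(F,G)$, and $\dim V'$ is the rank of this tensor. This gives the bound on $\dim V'$.

Apply the nine lemma [BBD, Proposition 1.1.11] to the square formed by $F\to V'\otimes G[1]$ and $E\to V\otimes G[1]$. It gives exact triangles
$$V'\otimes G\to\tilde M\to F,\qquad \tilde M\to M\to M'',\qquad (V/V')\otimes G\to M''\to Q,$$
with $\tilde M\to M$ compatible with $\psi$.

The third triangle shows that $M''$ has no cohomology below degree $-1$, and that $\mathcal H^{-1}(M'')\subset\mathcal H^{-1}(Q)\in\mathcal F_s$. The first two then show that $\tilde M$ is a sheaf, and that the kernel of $\tilde M\to M$ is $\mathcal H^{-1}(M'')$. This kernel has $\delta\le0$. The image $M'$ of $\tilde M$ therefore contains $\psi(V'\otimes G)$ and satisfies
$$\delta(M')\ge\delta(\tilde M)=\delta(F)+\delta(G)\dim V'.$$
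By (2.3) this is the claim. ∎

**Theorem 4.3.** *Let $(V,M,\psi)$ be a semistable system whose cone $E$ satisfies $\ell(E)=0$ and $\delta(E)\le\Delta$. Then $E\in\mathcal S$, and the natural map $V^*\to\operatorname{Ext}^1(E,G)$ is an isomorphism. If the system is stable, then so is $E$.*

*Proof.* A torsion-free quotient $P$ of $\mathcal H^0(E)$ gives the subsystem $(V,\ker(M\to P))$, on which $\theta=-\delta(P)$. So $\delta(P)\ge0$, and Lemma 4.1 gives $E\in\mathcal P([0,1])$.

Take the Harder–Narasimhan triangle $F\to E\to Q$ with $F\in\mathcal P((1/2,1])$ and $Q\in\mathcal P([0,1/2])$. Then $\delta(F)\le\Delta$, and $\operatorname{Hom}(\mathcal P(1),F)=\operatorname{Hom}(\mathcal P(1),E)=0$.

If $F\ne0$, then $F\notin\mathcal S$, so Proposition 3.8 gives $\operatorname{ext}^1(F,G)<g\,\delta(F)$. Lemma 4.2 then produces a subsystem with $\theta>0$, a contradiction. Hence $E\in\mathcal P([0,1/2])$. Since $\ell(E)=0$, we conclude that $E\in\mathcal S$.

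Now let $F$ be any subobject of $E$ in $\mathcal S$. By Proposition 3.8, the subsystem given by Lemma 4.2 has $\dim V'\le g\,\delta(F)$. Semistability forces
$$\theta(V',M')=0,\qquad \dim V'=g\,\delta(F).$$
Note that $\dim V=g\,\delta(E)$ by (2.3). Taking $F=E$ gives $V'=V$, which says that $V^*\to\operatorname{Ext}^1(E,G)$ is injective. The two spaces have the same dimension, so the map is an isomorphism.

If $E$ has a proper non-zero subobject $F$ in $\mathcal S$, then $0<\dim V'<\dim V$, so the system is not stable. Finally, if $E=0$ then $V=0$ and $M=0$. ∎

## 5. Existence of $Z$-vortices on Bridgeland stable objects

Let $E\in\mathcal S$ with $\delta(E)\le\Delta$. Put $V=\operatorname{Ext}^1(E,G)^*$, which has dimension $g\,\delta(E)$ by Proposition 3.8. Complete the universal map $E\to V\otimes G[1]$ to an exact triangle
$$V\otimes G\xrightarrow{\ \psi\ }M\longrightarrow E\longrightarrow V\otimes G[1]. \tag{5.1}$$
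At this stage $M$ is only a complex. We show that it is a vector bundle and that the resulting system is semistable. Both facts follow from one lemma.

**Lemma 5.1.** *Let $(V'',M'')$ be a system with cone $Q$. Let $E\to Q\to N$ be an exact triangle with $N\in\mathcal P([1,2])$, and suppose that $V''^*\to\operatorname{Ext}^1(Q,G)$ is injective. Then $\theta(V'',M'')\ge0$. If equality holds, then $Q$ and $N[-1]$ lie in $\mathcal S$.*

*Proof.* The triangle shows that the phases of $Q$ are at least $1/2$, and that $\delta(Q)=\delta(E)+\delta(N)\le\Delta$. By Lemma 4.1, $Q\in\mathcal P([1/2,1])$ and $\operatorname{Hom}(\mathcal P(1),Q)=0$. Proposition 3.8 gives
$$\theta(V'',M'')\ge\delta(Q)-\frac{\operatorname{ext}^1(Q,G)}{g}\ge0,$$
and equality forces $Q\in\mathcal S$.

In that case $N$ is the cone of a morphism in $\mathcal S$. Its Harder–Narasimhan factors are the shifted kernel, of phase $3/2$, and the cokernel, of phase $1/2$. As $N\in\mathcal P([1,2])$, the cokernel vanishes. ∎

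### 5.1. Local freeness

**Proposition 5.2.** *The complex $M$ in (5.1) is a vector bundle.*

*Proof.* The complex $M$ has cohomology in degrees $-1$ and $0$, with $\mathcal H^{-1}(M)\subset\mathcal H^{-1}(E)\in\mathcal F_s$. Let $\bar M=\mathcal H^0(M)^{\vee\vee}$, which is locally free because $X$ is a surface. Let $N$ be the cone of $M\to\bar M$.

Then $\mathcal H^{-2}(N)=\mathcal H^{-1}(M)$, the sheaf $\mathcal H^{-1}(N)$ is torsion, and $\mathcal H^0(N)$ is zero-dimensional. There is no other cohomology, so $N\in\mathcal P([1,2])$.

Let $Q$ be the cone of $V\otimes G\to\bar M$. The octahedral axiom gives an exact triangle $E\to Q\to N$, compatible with the maps to $V\otimes G[1]$. In particular $V^*\to\operatorname{Ext}^1(Q,G)$ is injective. Moreover
$$\theta(V,\bar M)=\delta(Q)-\delta(E)=\delta(N)\le0.$$
By Lemma 5.1, $\delta(N)=0$ and $N[-1]\in\mathcal S$. Non-zero objects of $\mathcal S$ have $\delta>0$, so $N=0$. ∎

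Write $\Phi(E)$ for the system $(V,M,\psi)$. It is determined by $E$ up to isomorphism, it has $\theta=0$, and its formation commutes with direct sums.

### 5.2. Stability of the system

**Theorem 5.3.** *The system $\Phi(E)$ is semistable. If $E$ is stable, then so is $\Phi(E)$.*

*Proof.* Let $(V',M')$ be a subsystem. We first saturate $M'$, which does not decrease $\theta$.

Next let $P$ be the maximal torsion-free quotient of $M'/\psi(V'\otimes G)$ with all slopes less than $s$, and replace $M'$ by the kernel of $M'\to P$. This strictly increases $\theta$ unless $P=0$, and $M/M'$ remains torsion-free. After these steps, the cone $F$ of $(V',M')$ lies in $\mathcal P([0,1])$ by Lemma 4.1.

Let $Q$ be the cone of the quotient system $(V'',M'')=(V/V',M/M')$. We have an exact triangle $E\to Q\to F[1]$. The composition
$$V''^*\to\operatorname{Ext}^1(Q,G)\to\operatorname{Ext}^1(E,G)=V^*$$
is the inclusion. Lemma 5.1 therefore gives $\theta(V',M')=-\theta(V'',M'')\le0$. This proves semistability.

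Now suppose that $E$ is stable and that the original subsystem has $\theta=0$. Then $P=0$, and equality holds in Lemma 5.1. So $0\to F\to E\to Q\to0$ is exact in $\mathcal S$, and either $F=0$ or $Q=0$.

By (2.3), a system with zero cone and $\theta=0$ is zero. Hence the saturation of the original subsystem is zero or all of $\Phi(E)$, as required. ∎

### 5.3. Proofs of the main results

*Proof of Theorem 1.3.* Take $R$ and $L$ from Lemma 3.2, take $C$ from Section 3.4, and put $\Delta=|\delta(v)|$.

If $E\in\mathcal S$ has Chern character $v$, then $\Phi(E)$ has type $v$, since $g\,\delta(v)=-\chi(v,G)$. It is locally free by Proposition 5.2 and semistable by Theorem 5.3, and its cone is $E$.

Conversely, by Theorem 4.3 a semistable system of type $v$ has cone $E\in\mathcal S$, and its map $E\to V\otimes G[1]$ is the universal one. The system is therefore isomorphic to $\Phi(E)$. This proves the bijection and the local freeness. Stability is preserved by Theorems 4.3 and 5.3.

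If $E$ is polystable, then so is $\Phi(E)$, by additivity. If the system is polystable, the cones of its stable summands are direct summands of $E$. They therefore lie in $\mathcal S$ and have $\delta\le\Delta$, so they are stable by Theorem 4.3. ∎

*Proof of Theorem 1.1.* We have shown that $\eta$ is ample with degree at least one on every curve, and that $\lambda>0$. By Corollary 2.5, a complex of type $v$ admits a solution of (1.2) exactly when it is a polystable system. By Theorem 1.3, this happens exactly when it represents a polystable object of $\mathcal A_{\omega,B}$, and every such object with Chern character $v$ is represented by exactly one such complex up to isomorphism. The metrics are unique up to automorphisms by Theorem 2.4. ∎

*Proof of Corollary 1.2.* For $k\gg0$, the $\sigma_{k\omega,B}$-polystable objects of the heart with Chern character $v$ are the $(B-K/2)$-twisted Gieseker polystable sheaves [Br, Proposition 14.2], [LQ], [Ma]. Since $B-K/2$ is a multiple of $\omega$, this is ordinary Gieseker polystability. Theorem 1.1 applies once $k^2\omega^2\ge R$. ∎

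**Remark 5.4.** For fixed $v$, the conditions in Lemma 3.2 and the bound on $n$ are open, so one background serves for all nearby stability conditions. Crossing a Bridgeland wall for $v$ thus amounts to varying $\eta$ and $\tau$ in (1.2), with $G$, $\dim V$ and $\operatorname{ch}(M)$ fixed.
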